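\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\pf}{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{Stationarity and regularity of stable weakly harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a weakly harmonic map from a domain in $\R^n$ into the sphere $\Sp^k$, $k\ge5$, is stationary whenever it is stable or has locally finite Morse index. The dimension $n\ge 3$ is arbitrary. Consequently the singular set of such a map has dimension at most $n-6$ for $k=5$ and at most $n-7$ for $k\ge6$, and both bounds are attained. Stationarity fails for $k=2$, and for $k=3,4$ we obtain only partial regularity. The proof rests on a two-point maximum principle whose exponents do not depend on $n$.
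\end{abstract}

\section{Introduction}

For $n\ge3$ and $k\ge2$, let $\Omega\subset\R^n$ be an open set and $\Sp^k\subset\R^{k+1}$ the unit sphere. A map $u\in W^{1,2}_{\rm loc}(\Omega,\Sp^k)$ is {\it weakly harmonic} if
\begin{equation}\label{wh}
\int_\Omega\nabla u\cdot\nabla\xi=\int_\Omega|\nabla u|^2\,u\cdot\xi
\end{equation}
for every compactly supported $\xi\in W^{1,2}\cap L^\infty(\Omega,\R^{k+1})$. There are two classical ways to strengthen this notion. A weakly harmonic map is {\it stable} if the second variation of the Dirichlet energy in the target is nonnegative, that is,
\begin{equation}\label{stable}
Q_u(\xi):=\int_\Omega\big(|\nabla\xi|^2-|\nabla u|^2|\xi|^2\big)\ge0
\end{equation}
for all such $\xi$ with $\xi\cdot u=0$. It is {\it stationary} if the first variation in the domain vanishes, that is,
\begin{equation}\label{stat}
\int_\Omega\big(2\,\partial_iu\cdot\partial_ju\,\partial_iX^j-|\nabla u|^2\,{\rm div}\,X\big)=0,
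\quad\forall\ X\in C_c^\infty(\Omega,\R^n).
\end{equation}
Energy minimizers have both properties. Smooth harmonic maps satisfy (\ref{stat}) automatically, so stationarity is a condition on the singularities.

Weakly harmonic maps from surfaces into spheres are smooth by H\'elein \cite{He}, but for $n\ge3$ they can be discontinuous everywhere, as shown by Rivi\`ere \cite{Ri}. Partial regularity was proved for minimizers by Schoen--Uhlenbeck \cite{SU1,SU2}, and for stationary maps by Evans \cite{Ev} and Bethuel \cite{Be}. Much more is known for maps that are both stable and stationary. Following the work of Hong--Wang \cite{HW} and Lin--Wang \cite{LW}, Li \cite{Li} recently obtained the optimal bound: if $k\ge3$ and $u$ is stable and stationary, then
\begin{equation}\label{li}
\dim_{\mathcal H}\Sing(u)\le n-\min\{k+1,7\},
\end{equation}
where a negative bound means that the set is empty. For $k=5$ and $k\ge10$ this is already contained in \cite{LW}. We refer to Hsu \cite{Hs} and Krantz \cite{Kr} for other targets, and to Karpukhin--Stern \cite{KS} for stationary maps of finite index.

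These results on stable maps all assume stationarity, which supplies the monotonicity formula and hence homogeneous tangent maps. It is natural to ask whether this assumption is needed, or whether it already follows from stability. As far as we know, the question has been open for every $k\ge3$. The closest result is due to Vinokurov \cite{Vi}, who treats weakly harmonic maps for which the scalar operator $-\Delta-|\nabla u|^2$ has finite index. That hypothesis is stronger than finiteness of the index of $Q_u$, and it makes $u$ locally minimizing. In this paper we answer the question for all $k\ge5$ and all $n$.

\medskip
\noindent{\bf Notations}: $B_r(x)$ is the open ball with center $x$ and radius $r$, and $B_r=B_r(0)$. The singular set $\Sing(u)$ is the complement in $\Omega$ of the largest open set on which $u$ is smooth. We write
$$E(x,r)=r^{2-n}\int_{B_r(x)}|\nabla u|^2,\qquad\theta=\frac{k-2}{k}.$$
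The {\it Morse index} of $u$ in an open set $U$ is the supremum of the dimensions of the spaces of fields $\xi$ as in (\ref{stable}), supported in $U$, on which $Q_u$ is negative definite. The index is {\it locally finite} if it is finite in some neighborhood of each point. For matrices, $\langle M,N\rangle={\rm tr}(M^TN)$ and $|M|^2=\langle M,M\rangle$. The sum of the singular values of an $n\times n$ matrix is the norm
$$\|M\|_*=\max_{O\in O(n)}\langle O,M\rangle .$$

Our main result is the following.

\begin{theorem}\label{main}
For $n\ge3$ and $k\ge5$, every weakly harmonic map $u\in W^{1,2}_{\rm loc}(\Omega,\Sp^k)$ of locally finite Morse index is stationary. In particular, every stable weakly harmonic map into $\Sp^k$ is stationary.
\end{theorem}

Together with (\ref{li}), this gives optimal regularity with no hypothesis on domain variations.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main}, $u$ is smooth if $n\le\min\{k,6\}$. In general,
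$$\dim_{\mathcal H}\Sing(u)\le n-6\ \ \text{for }k=5,\qquad\dim_{\mathcal H}\Sing(u)\le n-7\ \ \text{for }k\ge6.$$
\end{corollary}

\begin{remark}{\rm
(i) Theorem \ref{main} is false for $k=2$. Let $\phi$ be a M\"obius transformation of $\Sp^2$ that is not an isometry, and let $u(x)=\phi(x/|x|)$ on $B_1\subset\R^3$. This weakly harmonic map is stable, because $\phi$ is stable on each sphere $|x|=r$ and the origin has zero capacity. It is not stationary, because $\int_{\Sp^2}x|\nabla\phi|^2\ne0$ (see \cite{BCL}).\\
(ii) The bounds in Corollary \ref{cor} are attained by the cylindrical extensions of $x/|x|:\R^6\to\Sp^5$ and $x/|x|:\R^7\to\Sp^6\subset\Sp^k$. These maps are minimizing by \cite{Lin} and \cite{JK2}.}
\end{remark}

There are two steps in the proof of Theorem \ref{main}. The first, which is the heart of the paper, bounds the increments of a harmonic map by a positive supersolution of a scalar Schr\"odinger operator.

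\begin{theorem}\label{two}
For $n,k\ge3$, let $\alpha,\vartheta,\gamma$ satisfy
\begin{equation}\label{par}
\frac12<\alpha\le\frac{k-1}{k},\qquad\frac{k-1}{k}\,\alpha<\vartheta\le\alpha,\qquad0<\gamma<2\alpha-1.
\end{equation}
Let $K\subset\overline{B_1}$ be compact with $\mathcal H^{n-2}(K)=0$, and let $u\in C^\infty(B_1\setminus K,\Sp^k)$ be a harmonic map. If $\Psi\in C^2(B_1\setminus K)$ satisfies $\Psi\ge1$ and $\Delta\Psi+\vartheta|\nabla u|^2\Psi\le0$, then
\begin{equation}\label{twoest}
|u(x)-u(y)|^\alpha\le C\,|x-y|^\gamma\sqrt{\Psi(x)\Psi(y)},\quad\forall\ x,y\in B_{1/2}\setminus K,
\end{equation}
where $C=C(n,k,\alpha,\vartheta,\gamma)$.
\end{theorem}

The proof doubles the variables, as in Ishii--Lions \cite{IL} and in the reflection coupling of Lindvall--Rogers \cite{LR}. The coupling is chosen according to the gradients at the two points, an idea that also appears in the theory of stochastic games \cite{LP}. The maximum principle for the distance between two harmonic maps, divided by supersolutions, goes back to J\"ager--Kaul \cite{JK1}. The new ingredient is the matrix inequality of Lemma \ref{matrix}. It shows that the curvature of the target costs at most $k-1$ directions of the domain, however large $n$ is.

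In the second step we compare $u$ with its deformations in the domain. Since the nonlinearity in (\ref{wh}) is normal to the sphere, the difference of the energies is bounded below by a quadratic error, and a Hardy-type inequality controls that error. This device is familiar from proofs of energy convexity and uniqueness; see Hineman--Huang--Wang \cite{HHW} for biharmonic maps. Here stability provides both the Hardy-type inequality and the function $\Psi$, and (\ref{twoest}) makes the error $o(t)$ for a deformation of size $t$.

For the two remaining spheres we prove a weaker statement.

\begin{theorem}\label{low}
For $n\ge3$ and $k\in\{3,4\}$, let $u\in W^{1,2}_{\rm loc}(\Omega,\Sp^k)$ be weakly harmonic with locally finite Morse index. Then $\dim_{\mathcal H}\Sing(u)<n-2$. If $k=4$, then $\dim_{\mathcal H}\Sing(u)\le n-\frac83$.
\end{theorem}

\begin{remark}{\rm
We do not prove stationarity for $k=3,4$. For these values, the exponents allowed by (\ref{par}) are too small for the argument of \S4.}
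\end{remark}

In \S2 we derive a preliminary $\epsilon$-regularity statement from stability. In \S3 we prove Theorem \ref{two}. In \S4 we prove Theorem \ref{main}, Corollary \ref{cor} and Theorem \ref{low}.

\section{$\epsilon$-regularity}

Before the maximum principle can be applied, we need to know that $u$ is smooth outside a small closed set. Throughout this section $k\ge3$. We begin by reducing to the stable case; compare \cite{KS,Vi}.

\begin{lemma}\label{index}
A weakly harmonic map of locally finite Morse index is stable in a neighborhood of each point.
\end{lemma}

\pf Fix $x_0$. Suppose that $u$ is unstable in every punctured ball around $x_0$. Then we can choose successively infinitely many fields with $Q_u<0$, whose supports are disjoint and shrink to $x_0$. This contradicts the finiteness of the index. Hence $u$ is stable in some $B_r(x_0)\setminus\{x_0\}$.

Take cut-off functions $0\le\chi_j\le1$ that vanish near $x_0$, with $\chi_j\to1$ a.e.\ and $\|\nabla\chi_j\|_{L^2}\to0$. For a bounded field $\xi$ supported in $B_r(x_0)$, dominated convergence gives $Q_u(\xi)=\lim_jQ_u(\chi_j\xi)\ge0$. \qed

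The inequality (\ref{hardy}) below is the classical consequence of testing stability with conformal vector fields \cite{Xin,Le,SU2,HW}. Subtracting suitable Killing fields yields a Caccioppoli inequality as well.

\begin{lemma}\label{basic}
If $u$ is weakly harmonic and stable in $\Omega$, then for all $\varphi\in C_c^\infty(\Omega)$ and $a\in\R^{k+1}$,
\begin{align}
\theta\int|\nabla u|^2\varphi^2&\le\int|\nabla\varphi|^2,\label{hardy}\\
\int|\nabla u|^2\varphi^2&\le9\int|u-a|^2|\nabla\varphi|^2.\label{cacc}
\end{align}
\end{lemma}

\pf Set $W=\varphi(u-a)$, $Y=u\cdot(u-a)$ and $\lambda=u\cdot W=\varphi Y$. For the standard basis $e_1,\dots,e_{k+1}$ of $\R^{k+1}$, the fields $\xi_l=\lambda e_l-u^lW$ are orthogonal to $u$. Since $u\cdot\partial_iu=0$,
$$\sum_l|\xi_l|^2=(k-1)\lambda^2+|W|^2,\qquad\sum_l|\nabla\xi_l|^2=(k-1)|\nabla\lambda|^2+|\nabla W|^2+|W|^2|\nabla u|^2.$$
Summing (\ref{stable}) over $l$, we obtain
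\begin{equation}\label{sum}
(k-1)\int\big(|\nabla\lambda|^2-|\nabla u|^2\lambda^2\big)+\int|\nabla W|^2\ge0.
\end{equation}
Let $I=\int\varphi^2Y|\nabla u|^2$. Testing (\ref{wh}) with $\varphi^2Ya$ and with $\varphi^2(u-a)$ gives
$$\int\big(|\nabla\lambda|^2-|\nabla u|^2\lambda^2\big)=\int Y^2|\nabla\varphi|^2-I,\qquad\int|\nabla W|^2=\int|u-a|^2|\nabla\varphi|^2+I.$$
Since $|Y|\le|u-a|$, (\ref{sum}) implies $\theta I\le\int|u-a|^2|\nabla\varphi|^2$. For $a=0$ this is (\ref{hardy}). For general $a$, using $\theta\ge\frac13$, we get $\int|\nabla W|^2\le4\int|u-a|^2|\nabla\varphi|^2$. Now (\ref{cacc}) follows from $\varphi\nabla u=\nabla W-(u-a)\otimes\nabla\varphi$. \qed

By density and Fatou's lemma, (\ref{hardy}) holds for all $\varphi\in W_0^{1,2}(\Omega)$. The passage from (\ref{cacc}) to partial regularity follows the direct method described in \cite{Gi}.

\begin{proposition}\label{eps}
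There exist $\epsilon_0>0$ and $q\in(2,3)$, depending only on $n$ and $k$, with the following property. If $u$ is weakly harmonic and stable in $\Omega$, then
$$E(x,r)\ge\epsilon_0\quad\text{whenever }x\in\Sing(u)\text{ and }B_r(x)\subset\subset\Omega,$$
and $\mathcal H^{n-q}(\Sing(u))=0$.
\end{proposition}

\pf By (\ref{cacc}), the Sobolev--Poincar\'e inequality and Gehring's lemma \cite[Chapter V]{Gi}, there is $q\in(2,3)$ such that
\begin{equation}\label{geh}
\Big(r^{q-n}\int_{B_{r/2}(x)}|\nabla u|^q\Big)^{2/q}\le C\,E(x,r)\quad\text{for }B_r(x)\subset\subset\Omega.
\end{equation}
Let $h$ be the harmonic function in $B=B_{r/2}(x)$ with the boundary values of $u$. Then $|h|\le1$, and $r^{-n}\int_B|u-h|^2\le CE(x,r)$ by Poincar\'e's inequality. We test (\ref{wh}) with $u-h$, and use H\"older's inequality, (\ref{geh}) and $\frac q{q-2}\ge2$. This gives
$$r^{2-n}\int_B|\nabla(u-h)|^2\le r^{2-n}\int_B|\nabla u|^2|u-h|\le C\,E(x,r)^{2-2/q}.$$
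Combining this with the interior gradient estimate for $h$, we have
$$E(x,\tau r)\le C\big(\tau^2+\tau^{2-n}E(x,r)^{1-2/q}\big)E(x,r),\quad0<\tau<\tfrac14.$$
Fix $\tau$ with $C\tau\le\frac12$. Then $E(x,\tau r)\le\tau E(x,r)$ whenever $E(x,r)$ is small enough.

If $E(x_0,r)<\epsilon_0$ with $\epsilon_0$ small, we can iterate this at every center in $B_{r/2}(x_0)$, starting from the radius $r/2$. By Morrey's lemma $u$ is H\"older continuous near $x_0$, and hence smooth there. This proves the first assertion. By H\"older's inequality, every singular point then satisfies $\liminf_{r\to0}r^{q-n}\int_{B_r(x)}|\nabla u|^q>0$. Since $\nabla u\in L^q_{\rm loc}$, such points form an $\mathcal H^{n-q}$-null set. \qed

\section{A two-point estimate}

In this section we prove Theorem \ref{two}. Fix parameters as in (\ref{par}) and put
$$\varepsilon=1-\frac\vartheta\alpha,\qquad\text{so that}\quad0\le\varepsilon<\frac1k\quad\text{and}\quad1-\varepsilon\ge\alpha.$$
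We first isolate the algebraic part of the argument.

\begin{lemma}\label{matrix}
There is $c_0>0$ with the following property. Let $s\in[0,1]$, $c=\sqrt{1-s^2}$, $m\in[0,\gamma]$, $\nu\in\Sp^{n-1}$ and $R=I-2\nu\otimes\nu$. For $a,b\in\R^n$, $A,B\in\R^{(k-1)\times n}$ and $O\in O(n)$, define
\begin{align*}
J(O)={}&|A-BO|^2-2\varepsilon s^2\big(|A|^2+|B|^2\big)-|a-O^Tb|^2+2(1-\varepsilon)s^2\big(|a|^2+|b|^2\big)\\
&+2\big|\sqrt\alpha\,c\,a-\sqrt m\,\nu\big|^2+2\big|\sqrt\alpha\,c\,b-\sqrt m\,\nu\big|^2-2(n-2)+2\langle O,R\rangle.
\end{align*}
Then
$$\max_{O\in O(n)}J(O)\ge c_0\big(1+|a|^2+|b|^2\big).$$
\end{lemma}

\pf Set $\omega=1-2\varepsilon s^2$ and $\kappa=\alpha c^2+(1-\varepsilon)s^2$. Since $\alpha\le\kappa\le1-\varepsilon s^2$, we have
\begin{equation}\label{kap}
0<2\alpha-1\le2\kappa-1\le\omega\le1.
\end{equation}
Let $M=R+b\otimes a$ and $N=B^TA$. We expand the squares, maximize over $O$, and use $|A|^2+|B|^2\ge2\|N\|_*$. This gives
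\begin{equation}\label{J1}
\begin{split}
\max_OJ(O)\ge{}&(2\kappa-1)\big(|a|^2+|b|^2\big)-4\sqrt{\alpha m}\,c\,\big(|a|+|b|\big)+4m\\
&-2(n-2)+2\big(\omega\|N\|_*+\|M-N\|_*\big).
\end{split}
\end{equation}

\noindent{\it Claim} 1. $\ \omega\|N\|_*+\|M-N\|_*\ge\omega\big(n-1+\big||a||b|-1\big|\big)+(1-\omega)(n-k)$.

\smallskip
By the triangle inequality, the left side is at least $\omega\|M\|_*+(1-\omega)\|M-N\|_*$. The matrix $b\otimes a-N$ has rank at most $k$. Hence $M-N$ agrees with the isometry $R$ on a subspace of dimension at least $n-k$, and $\|M-N\|_*\ge n-k$.

It remains to estimate $\|M\|_*$. The triangle inequality gives $\|M\|_*\ge n-|a||b|$. If $a,b\ne0$, let $O'$ be the identity or a reflection in a hyperplane, chosen to map $a/|a|$ to $Rb/|b|$. Then
$$\|M\|_*=\|I+Rb\otimes a\|_*\ge{\rm tr}\,O'+|a||b|\ge n-2+|a||b|.$$
The last bound is trivial if $a$ or $b$ vanishes. The larger of the two bounds equals $n-1+\big||a||b|-1\big|$, which proves {\it Claim} 1.

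\medskip
Write $\sigma=\frac12(|a|+|b|)$ and $\tau=\frac12(|a|-|b|)$. By (\ref{J1}) and {\it Claim} 1, $\max_OJ(O)\ge4j$, where
$$j=\Big(\kappa-\frac12\Big)(\sigma^2+\tau^2)-2\sqrt{\alpha m}\,c\,\sigma+m+\frac12-(k-1)\varepsilon s^2+\frac\omega2\,\big|\sigma^2-\tau^2-1\big|.$$
Note that $n$ no longer appears.

\medskip
\noindent{\it Claim} 2. $\ j>0$ for all $(s,m,\sigma,\tau)\in[0,1]\times[0,\gamma]\times\R^2$.

\smallskip
Let $0<X\le2\alpha-1$ and $t=2X-(2\kappa-1)$. By (\ref{kap}), $|t|\le\omega$. So the last term of $j$ is at least $\frac t2(\sigma^2-\tau^2-1)$, and
$$j\ge X\sigma^2-2\sqrt{\alpha m}\,c\,\sigma+(2\kappa-1-X)\tau^2+m+\alpha c^2-X+(1-k\varepsilon)s^2.$$
The coefficient of $\tau^2$ is nonnegative. Minimizing in $\sigma$, we arrive at
\begin{equation}\label{factor}
j\ge\frac{(X-m)(\alpha c^2-X)}{X}+(1-k\varepsilon)s^2.
\end{equation}
Recall that $k\varepsilon<1$. If $s>0$ and $m>0$, take $X=m$. If $s>0$ and $m=0$, take $X$ small. If $s=0$, take $X=2\alpha-1$, which lies strictly between $m$ and $\alpha$. In each case the right side of (\ref{factor}) is positive. This proves {\it Claim} 2.

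\medskip
Finally, $j$ is continuous and $j\ge(\alpha-\frac12)(\sigma^2+\tau^2)-2|\sigma|-1$. By {\it Claim} 2 and compactness, $j/(1+\sigma^2+\tau^2)$ has a positive lower bound. Since $|a|^2+|b|^2=2(\sigma^2+\tau^2)$, the lemma follows. \qed

\noindent{\bf Proof of Theorem \ref{two}}. We may assume that $u$ is not constant. Fix
$$\eta=\min\Big\{\frac14,\frac{c_0}{40}\Big\},$$
with $c_0$ from Lemma \ref{matrix}, and let $0<\delta<1$.

\medskip
\noindent{\it Step} 1. {\it The auxiliary function.} For each $j\ge1$, cover $K$ by finitely many balls $B_{r_{ij}}(x_{ij})$ with $x_{ij}\in K$ and $\sum_ir_{ij}^{n-2}\le2^{-j}$. The function
$$z(x)=\sum_{i,j}r_{ij}^{n-2}\,|x-x_{ij}|^{2-n}$$
is nonnegative and harmonic in $\R^n\setminus K$, and $z(x)\to\infty$ as $x\to K$. (Take $z=0$ if $K=\emptyset$.) With $\zeta(x)=1-|x|^2$, define
$$\psi=\log\Psi+\eta\log(1+\delta z)-4\log\zeta\quad\text{on }B_1\setminus K.$$
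Then $\psi\ge-4\log\zeta\ge0$, and $\psi\to\infty$ at $K\cup\partial B_1$. Let $V_1,V_2,V_3$ be the gradients of $\log\Psi$, $\log(1+\delta z)$ and $-4\log\zeta$. We have
\begin{align*}
\Delta\psi&\le-|V_1|^2-\eta|V_2|^2-\vartheta|\nabla u|^2-4\Delta\log\zeta,\\
|\nabla\psi|^2&\le(1+2\eta)\big(|V_1|^2+\eta|V_2|^2+\eta^{-1}|V_3|^2\big).
\end{align*}
Therefore, with $C_1=C_1(n,\eta)$,
\begin{equation}\label{psi}
-\Delta\psi\ge(1-2\eta)|\nabla\psi|^2+\vartheta|\nabla u|^2-C_1\zeta^{-2}.
\end{equation}

Set $g(r)=(r^\eta+\delta)^{\gamma/\eta}$. For $x,y\in B_1\setminus K$ with $u(x)\ne u(y)$, define
$$G(x,y)=\alpha\log\frac{|u(x)-u(y)|}{2}-\log g(|x-y|)-\frac{\psi(x)+\psi(y)}{2}.$$
Since $g\ge g(0)>0$, the superlevel sets of $G$ are compact subsets of its domain. Hence $G$ attains its maximum $G_0$ at some point $(x,y)$, and $x\ne y$. We shall bound $G_0$ from above, independently of $\delta$. We may assume $G_0\ge0$.

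Put
$$r=|x-y|,\qquad\nu=\frac{x-y}{r},\qquad m=\frac{rg'(r)}{g(r)}=\frac{\gamma r^\eta}{r^\eta+\delta}\in(0,\gamma).$$
From the definition of $G$ we get $r^\gamma\le g(r)\le e^{-G_0}\zeta(x)^2\zeta(y)^2\le1$. Hence $r\le r^\gamma$ and $m\ge\gamma r/2$, so that
\begin{equation}\label{cut}
\frac{r^2}{m}\big(\zeta(x)^{-2}+\zeta(y)^{-2}\big)\le\frac4\gamma\,e^{-G_0}.
\end{equation}

\noindent{\it Step} 2. {\it First derivatives.} Let $s=\frac12|u(x)-u(y)|\in(0,1]$ and $c=\sqrt{1-s^2}$. Choose orthonormal vectors $e,e'\in\R^{k+1}$ such that
$$u(x)=se+ce',\qquad u(y)=-se+ce'.$$
Identify $\{e,e'\}^\perp$ with $\R^{k-1}$. The tangent space of $\Sp^k$ at $u(x)$ is spanned by this subspace and $ce-se'$. At $u(y)$ it is spanned by this subspace and $ce+se'$. So there are $a,b\in\R^n$ and $A,B\in\R^{(k-1)\times n}$ with
$$\nabla u(x)=\mu\big((ce-se')\otimes a+A\big),\qquad\nabla u(y)=\mu\big((ce+se')\otimes b+B\big),\qquad\mu=\frac{2s\sqrt m}{r\sqrt\alpha}.$$
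In these variables,
\begin{equation}\label{pot}
\frac\vartheta2\big(|\nabla u(x)|^2+|\nabla u(y)|^2\big)=\frac m{r^2}\,2(1-\varepsilon)s^2\big(|a|^2+|b|^2+|A|^2+|B|^2\big),
\end{equation}
and the conditions $\nabla_xG=\nabla_yG=0$ read
\begin{equation}\label{first}
\nabla\psi(x)=\frac{2\sqrt m}{r}\big(\sqrt\alpha\,c\,a-\sqrt m\,\nu\big),\qquad
\nabla\psi(y)=-\frac{2\sqrt m}{r}\big(\sqrt\alpha\,c\,b-\sqrt m\,\nu\big).
\end{equation}

\noindent{\it Step} 3. {\it Second derivatives.} For $O\in O(n)$ and a function $F$ of $(x,y)$, let
$$\mathcal LF=\frac{d^2}{dt^2}\Big|_{t=0}\ \sum_{i=1}^nF(x+tv_i,\,y+tOv_i),$$
where $v_1,\dots,v_n$ is the standard basis of $\R^n$. Then $\mathcal LG\le0$ at the maximum point. On functions of $x$ alone or of $y$ alone, $\mathcal L$ is the Laplacian.

Let $w=u(x)-u(y)=2se$. The harmonic map equation gives
$$w\cdot\mathcal Lw=-\tfrac12|w|^2\big(|\nabla u(x)|^2+|\nabla u(y)|^2\big).$$
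The derivatives of $w$ in the directions $(v_i,Ov_i)$ form the matrix
$$D=\nabla u(x)-\nabla u(y)O=\mu\big(c\,e\otimes(a-O^Tb)-s\,e'\otimes(a+O^Tb)+A-BO\big).$$
We have $\mathcal L\log|w|=|w|^{-2}\big(|D|^2-2|D^Te|^2+w\cdot\mathcal Lw\big)$. Using $|a+O^Tb|^2=2|a|^2+2|b|^2-|a-O^Tb|^2$, we find
\begin{equation}\label{Lw}
\alpha\,\mathcal L\log|w|=\frac m{r^2}\Big(|A-BO|^2-|a-O^Tb|^2-2s^2\big(|A|^2+|B|^2\big)\Big).
\end{equation}

Next, regarded as a function of $r$, $m$ satisfies $0\le rm'\le\eta m$ and $r^2(\log g)''=rm'-m$. Hence
\begin{equation}\label{Lg}
\begin{split}
r^2\,\mathcal L\log g(|x-y|)&=m|I-O|^2+(rm'-2m)\big|(I-O)^T\nu\big|^2\\
&\le m\big(2(n-2)-2\langle O,R\rangle+4\eta\big),
\end{split}
\end{equation}
where $R=I-2\nu\otimes\nu$.

\medskip
\noindent{\it Step} 4. {\it Conclusion.} We insert (\ref{psi})--(\ref{Lg}) into the inequality $\frac{r^2}{m}\mathcal LG\le0$. The terms containing $\eta$ are bounded by
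$$4\eta+4\eta\Big(\big|\sqrt\alpha\,c\,a-\sqrt m\,\nu\big|^2+\big|\sqrt\alpha\,c\,b-\sqrt m\,\nu\big|^2\Big)\le20\eta\big(1+|a|^2+|b|^2\big).$$
Thus, for every $O\in O(n)$,
$$J(O)\le20\eta\big(1+|a|^2+|b|^2\big)+\frac{2C_1}{\gamma}\,e^{-G_0}.$$
By Lemma \ref{matrix} and the choice of $\eta$, it follows that $e^{G_0}\le4C_1/(\gamma c_0)$. So $G$ is bounded above by a constant independent of $\delta$. Letting $\delta\to0$ at any fixed pair of points of $B_{1/2}\setminus K$ gives (\ref{twoest}). \qed

\section{Proof of Theorem \ref{main}}

The statements to be proved are local. By Lemma \ref{index} and scaling, we may assume that $u$ is weakly harmonic and stable in a neighborhood of $\overline{B_1}$. Set $K=\Sing(u)\cap\overline{B_1}$. By Proposition \ref{eps}, $K$ is compact and $\mathcal H^{n-2}(K)=0$.

We first construct the function $\Psi$. That stability produces positive solutions is a classical principle \cite{FS}. We also need the fact that they become more integrable when $\vartheta$ is taken below $\theta$.

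\begin{lemma}\label{sol}
Let $p\ge1$ and $\vartheta>0$ satisfy
\begin{equation}\label{pcond}
\vartheta p^2<\theta(2p-1).
\end{equation}
Then there is $\Psi\in C^\infty(B_1\setminus K)$ such that $\Psi\ge1$, $\Psi^p-1\in W_0^{1,2}(B_1)$, and $\Delta\Psi+\vartheta|\nabla u|^2\Psi=0$ in $B_1\setminus K$.
\end{lemma}

\pf Let $V_j=\min\{|\nabla u|^2,j\}$. Since (\ref{pcond}) implies $\vartheta<\theta$, the operator $-\Delta-\vartheta V_j$ is coercive on $W_0^{1,2}(B_1)$ by (\ref{hardy}). Hence there is a solution of
$$-\Delta\Psi_j=\vartheta V_j\Psi_j\ \text{ in }B_1,\qquad\Psi_j=1\ \text{ on }\partial B_1.$$
It is bounded because $V_j$ is bounded, and testing with $(1-\Psi_j)_+$ shows that $\Psi_j\ge1$. We now test with $\Psi_j^{2p-1}-1$ and apply (\ref{hardy}) to $\Psi_j^p-1$:
$$\frac{2p-1}{p^2}\,\|\nabla\Psi_j^p\|_{L^2}^2\le\vartheta\int_{B_1}|\nabla u|^2\Psi_j^{2p}\le\vartheta\Big(\theta^{-1/2}\|\nabla\Psi_j^p\|_{L^2}+\|\nabla u\|_{L^2(B_1)}\Big)^2.$$
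By (\ref{pcond}), $\Psi_j^p-1$ is bounded in $W_0^{1,2}(B_1)$, and therefore so is $\Psi_j-1$. A subsequence converges weakly and a.e.\ to a function $\Psi\ge1$ with $\Psi^p-1\in W_0^{1,2}(B_1)$. Since $|\nabla u|^2$ is smooth in $B_1\setminus K$, the limit solves the equation there and is smooth. \qed

\noindent{\bf Proof of Theorem \ref{main}}. Choose
$$\alpha=\frac57,\qquad\gamma=\frac5{12},\qquad p=\frac54.$$
Then $\gamma<2\alpha-1=\frac37$ and $\alpha p<1$, while
\begin{equation}\label{super}
2\gamma p=\frac{25}{24}>1.
\end{equation}
For $k\ge5$ we have $\frac{k-1}{k-2}\le\frac43<\frac{168}{125}$. Equivalently,
$$\frac{k-1}{k}\,\alpha<\frac{24}{25}\,\theta=\frac{2p-1}{p^2}\,\theta.$$
Hence any $\vartheta$ slightly larger than $\frac{k-1}k\alpha$ satisfies both (\ref{par}) and (\ref{pcond}). Let $\Psi$ be given by Lemma \ref{sol}. Since $|u(x)-u(y)|\le2$ and $\alpha p<1$, raising (\ref{twoest}) to the power $2p$ gives
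\begin{equation}\label{inc}
|u(x)-u(y)|^2\le C\,|x-y|^{2\gamma p}\,\Psi(x)^p\,\Psi(y)^p,\quad\forall\ x,y\in B_{1/2}\setminus K.
\end{equation}

Let $X\in C_c^\infty(B_{1/2},\R^n)$. For small $|t|$, the map $\Phi_t(x)=x+tX(x)$ is a diffeomorphism of $B_{1/2}$ and equals the identity outside a compact subset of it. Put $u_t=u\circ\Phi_t$ and $w=u_t-u$. Since $|u|=|u_t|=1$, we have $2u\cdot w=-|w|^2$. Testing (\ref{wh}) with $w$ therefore yields
\begin{equation}\label{conv}
\int_{B_1}|\nabla u_t|^2-\int_{B_1}|\nabla u|^2=\int_{B_1}|\nabla w|^2-\int_{B_1}|\nabla u|^2|w|^2.
\end{equation}
The functions $\Psi^p\circ\Phi_t-1$ are bounded in $W_0^{1,2}(B_1)$, uniformly for small $|t|$. By (\ref{hardy}),
$$\int_{B_1}|\nabla u|^2\,(\Psi^p\circ\Phi_t)^2\le C,$$
and this includes the case $t=0$. Now (\ref{inc}) and the Cauchy--Schwarz inequality give
$$\int_{B_1}|\nabla u|^2|w|^2\le C|t|^{2\gamma p}\int_{B_1}|\nabla u|^2\,\Psi^p\,(\Psi^p\circ\Phi_t)\le C|t|^{2\gamma p}.$$
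Substituting this into (\ref{conv}) and using (\ref{super}), we obtain, for both signs of $t$,
\begin{equation}\label{last}
\int_{B_1}|\nabla u_t|^2\ge\int_{B_1}|\nabla u|^2-C|t|^{25/24}.
\end{equation}
By a change of variables, the left side of (\ref{last}) is a smooth function of $t$. Its derivative at $t=0$ is the integral in (\ref{stat}), and (\ref{last}) forces this derivative to vanish. A partition of unity gives (\ref{stat}) for every $X\in C_c^\infty(\Omega,\R^n)$. \qed

\noindent{\bf Proof of Corollary \ref{cor}}. By Lemma \ref{index} and Theorem \ref{main}, $u$ is stable and stationary in a neighborhood of each point. The conclusion follows from (\ref{li}). \qed

\noindent{\bf Proof of Theorem \ref{low}}. The first assertion follows from Lemma \ref{index} and Proposition \ref{eps}.

Let $k=4$, so that $\theta=\frac12$, and fix $0<\gamma<\frac13$. Choose $\alpha\in(\frac{1+\gamma}2,\frac23)$ and $\vartheta\in(\frac34\alpha,\frac12)$. Then (\ref{par}) holds, and so does (\ref{pcond}) with $p=1$. Let $\Psi\in W^{1,2}(B_1)$ be given by Lemma \ref{sol}, and write $\Psi_{x,r}$ for its mean over $B_r(x)$.

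For $x\in K\cap B_{1/2}$ and small $r$, Proposition \ref{eps}, (\ref{cacc}) and (\ref{twoest}) give
\begin{equation}\label{big}
\epsilon_0\le E(x,r/2)\le Cr^{-2n}\int_{B_r(x)}\int_{B_r(x)}|u(y)-u(y')|^\alpha\,dy\,dy'\le Cr^\gamma\,\Psi_{x,r}.
\end{equation}
On the other hand, $r^{2+2\gamma-n}\int_{B_r(x)}|\nabla\Psi|^2\to0$ as $r\to0$ for $\mathcal H^{n-2-2\gamma}$-a.e.\ $x$. At such a point, Poincar\'e's inequality gives $|\Psi_{x,r}-\Psi_{x,2r}|=o(r^{-\gamma})$. Summing over dyadic radii, we get $\Psi_{x,r}=o(r^{-\gamma})$, which is incompatible with (\ref{big}). Hence $\mathcal H^{n-2-2\gamma}(K\cap B_{1/2})=0$. Letting $\gamma\uparrow\frac13$ completes the proof. \qed

\end{document}
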